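# The largest embedded disc in a random hyperbolic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Weil–Petersson random surface is a closed hyperbolic surface of genus $g$ drawn from the natural volume on moduli space. Mirzakhani showed that the radius of its largest embedded disc has order $\log g$, but did not determine the constant. We prove that this radius is $\frac12\log(8g\log g)+o(1)$ in probability, and that its fluctuations, of order $1/\log g$, follow an explicit Gumbel law. We also find the area of the set where the injectivity radius exceeds a given value, up to the point where this set disappears.

Both results come from a sharp lower deviation estimate for the number of short geodesic loops at a point. To obtain it, we surround the point with many closed geodesics and cut along them. The cut surface plays the role of a random environment. Conditionally on it, the rays issued from the point split into groups driven by independent twist parameters.

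## 1 Introduction

Let $\mathcal M_g$ be the moduli space of closed, connected, oriented hyperbolic surfaces of genus $g$. We write $\mathbb P$ for the normalized Weil–Petersson volume and $X$ for a surface with this law. We use $|\cdot|$ for lengths, areas and volumes, so that $|X|=4\pi(g-1)$. The injectivity radius $\mathrm{inj}(x)$ is half the length of the shortest geodesic loop based at $x$. It is also the radius of the largest open disc embedded around $x$. Our object is
$$\mathrm{Emb}(X):=\max_{x\in X}\mathrm{inj}(x).$$

One may think of a wave emitted at $x$. Its front is a circle whose length grows like $e^t$, and $\mathrm{inj}(x)$ is the time at which the front first runs into itself. As in the birthday problem, this should happen when the front has length of order $\sqrt g$. The maximum over $x$ is governed by a lower deviation event: no collision occurs, although many are expected.

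The radius $\mathrm{Emb}(X)$ is one of the invariants studied by Mirzakhani [18], along with the systole, the Cheeger constant and the diameter. She proved that $\mathrm{Emb}(X)\ge\frac16\log g$ with high probability. See Monk [20] and Monk and Thomas [21] for further results on the geometry at this scale. The first moment method reaches $\frac12\log g$ (Proposition 1) and stops there.

In the other direction, comparing areas gives $\mathrm{Emb}(X)\le\log g+O(1)$, and some surfaces attain this bound (Bavard [4]). To our knowledge, nothing better was known for random surfaces, and even the convergence of $\mathrm{Emb}(X)/\log g$ was open.

Invariants defined by a minimum are much better understood. Limit laws are known for the systole [19] and for the non-simple systole [11, 13]. There the expected number of relevant curves stays bounded. For $\mathrm{Emb}(X)$ we need the probability, of order roughly $1/g$, that a point has no short loop when about $\log g$ such loops are expected.

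Our approach comes from the work of Bansaye and Berestycki [2] on lower deviations of branching processes in random environment. Their key step [2, Section 5.3] applies once the population has passed a threshold. They split it into $k$ groups which are independent given the environment. A deviation then requires all the groups to fail together, so a weak estimate for one group becomes a strong estimate for the whole population.

Here the population consists of the geodesic rays issued from $x$. At time about $\log k$ they can be split into $k$ groups, which enter disjoint half-planes. A surface has no branching property, so we have to construct the environment. It is the surface cut along $k$ closed geodesics bordering these half-planes. The independence then follows from Wolpert's formula.

Other ideas are borrowed as well. Regluing near a point is analogous to switchings and local resampling of regular graphs [23, 3]. Producing closed geodesics from mixing goes back to Margulis; see [15], and [7] for simple geodesics on expanders. Lemma 10 follows the arguments of [8, 5]. Reading an extreme value from the size of an uncovered set is classical for random coverings [10, 14]. The optimal spectral gap [1, 12] is not needed.

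## 2 Main results

A *loop* at $x$ is a nontrivial geodesic arc from $x$ to $x$. Its *angle* is the angle between its initial direction and that of the reversed loop. It is of *simple type* if it is freely homotopic to a simple closed geodesic. We start with a first moment bound in the spirit of [18, 20].

**Proposition 1.** *Let $x$ be uniform in $X$, $t\ge0$ and $0<\varphi\le\pi$. The expected number of loops of simple type at $x$, with length at most $t$ and angle at most $\varphi$, is at most $C\varphi e^t/g$, where $C$ is absolute. In particular $\mathbb P(\mathrm{inj}(x)\le t/2)=O(e^t/g)$.*

For $\lambda>0$, put
$$r(\lambda):=\tfrac12\log(8g\lambda),\qquad T_\lambda:=\{x\in X:\ \mathrm{inj}(x)>r(\lambda)\}.$$

### 2.1 The largest disc

**Theorem 2.** *For every $y\in\mathbb R$,*
$$\mathbb P\Big(\frac{e^{2\,\mathrm{Emb}(X)}}{8g}-\log g-2\log\log g\le y\Big)\ \xrightarrow{g\to\infty}\ \exp\Big(-\frac{16}{\pi^2}e^{-y}\Big).$$
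*In particular, $\mathrm{Emb}(X)-\frac12\log(8g\log g)\to0$ in probability.*

### 2.2 The area of the thick part

**Theorem 3.** *Let $\lambda=\lambda_g$ be bounded away from $0$, with $g\lambda^2e^{-\lambda}\to\infty$. Then*
$$e^{\lambda}\,|T_\lambda|/|X|\ \xrightarrow{g\to\infty}\ 1\qquad\text{in probability.}$$

For fixed $\lambda$, this shows that $e^{2\,\mathrm{inj}(x)}/(8g)$ is asymptotically exponential with mean one at a uniform point $x$.

The heuristic behind both theorems is as follows. The number of unoriented loops of length at most $2r(\lambda)$ at a point is close to a Poisson variable of mean $\lambda$, so it vanishes with probability $e^{-\lambda}$. Moving the point by $1/\lambda$ creates a bounded number of new loops. The surface therefore offers about $g\lambda^2$ independent trials.

Section 3 describes the analogue for graphs. In Section 4 we prove Proposition 1 and define the typical surfaces. Section 5 constructs the environment and proves the key lemmas. Section 6 gives the lower deviation estimate, and Section 7 deduces both theorems from it.

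## 3 A motivating example: the case of regular graphs

This section is not used later. In the $d$-regular configuration model on $N$ vertices, with $d\ge3$, explore the neighbourhood of a vertex one edge at a time. For $M=o(N^{2/3})$, the first $M$ edges form a tree with probability
$$\prod_{j=1}^M\frac{d(N-j)}{dN-2j+1}=\exp\Big(-\frac{(d-2)M^2}{2dN}+o(1)\Big).$$
This equals $1/N$ for some $M$ of order $\sqrt{N\log N}$, which matches the area $\sqrt{g\log g}$ of the disc in Theorem 2. The computation works because each new edge leads to a uniform place in the graph, even on a rare event. On a surface, we will obtain the same effect by crossing a long closed geodesic with a uniform twist.

## 4 Proof of Proposition 1 and typical surfaces

We use three known facts about $\mathbb P$.

* **(F1)** In the Fenchel–Nielsen coordinates of any pants decomposition, the Weil–Petersson volume is Lebesgue measure in the lengths and twists (Wolpert [22]).
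* **(F2)** There is an absolute constant $C$ such that, for every measurable $f\ge0$,
$$\mathbb E\sum_{c\text{ simple closed geodesic}}f(|c|)\le C\int_0^\infty f(l)\,\frac{\sinh^2(l/2)}{l}\,dl .$$
This is Mirzakhani's integration formula [17] combined with the volume bounds of [18, 19]. These are collected in [21, Sections 2.3–2.4].
* **(F3)** Let $h(X)=\inf\{|\partial A|/|A|:\ 0<|A|\le|X|/2\}$ be the Cheeger constant. There is $h_0>0$ such that $\mathbb P(h(X)\ge h_0)\to1$ (Mirzakhani [18]).

*Proof of Proposition 1.* Let $c$ be a simple closed geodesic of length $l$. The unoriented loops $\sigma$ freely homotopic to $c$ correspond to the points of the annular cover of $c$. If the point is at distance $\rho$ from the core and $\sigma$ has angle $\alpha$, then [6, Theorem 2.3.1] gives
$$\sinh\tfrac{|\sigma|}2=\sinh\tfrac l2\cosh\rho,\qquad \cosh\tfrac l2=\cosh\tfrac{|\sigma|}2\,\sin\tfrac\alpha2 .$$
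So the points with $|\sigma|\le t$ fill an area of at most $2l\sinh(t/2)/\sinh(l/2)$. If in addition $\alpha\le\varphi$, then $\cosh(l/2)\le\varphi e^{t/2}$. By (F2), the expectation is at most
$$\frac{Ce^{t/2}}g\int_0^\infty \mathbf 1\{\cosh(l/2)\le\varphi e^{t/2}\}\sinh(l/2)\,dl\le \frac{2C\varphi e^t}g .$$
Finally, a shortest loop at $x$ consists of two radii of the disc of radius $\mathrm{inj}(x)$. It is therefore simple, and hence of simple type. ∎

Let $N_X(t)$ be the number of simple closed geodesics of length at most $t$. The same area bound gives, on every surface,
$$|\{\mathrm{inj}\le t/2\}|\le 2e^{t/2}N_X(t).\tag{1}$$
We measure how much the balls of radius $s$ overlap themselves by
$$\mathcal D_X(s):=\frac1{|X|^2}\int_X\big(2\pi(\cosh s-1)-|B_X(x,s)|\big)\,dx .$$

Put $\bar w:=(\log\log g)^2$. Let $\mathcal H(h)$ be the set of surfaces with $h(X)\ge h$ and systole at least $1/\log g$. We define two classes $\mathcal G\subset\mathcal G'$, where $s$ ranges over the integers in $[1,\log g]$.

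* $X\in\mathcal G$ if $X\in\mathcal H(h_0)$, $N_X(t)\le e^{2t}$ for $\log\log g\le t\le60\bar w$, and $\mathcal D_X(s)\le(\log g)^2e^{2s}/g^2$.
* $X\in\mathcal G'$ if $X\in\mathcal H(h_0/4)$, $N_X(t)\le e^{2t}$ for $\log\log g\le t\le\bar w/2$, and $\mathcal D_X(s)\le(\log g)^2e^{2s}/g^2+g^{-1/2}$.

**Lemma 4.** $\mathbb P(X\in\mathcal G)\to1$.

*Proof.* By (F2), $\mathbb EN_X(t)\le Ce^t$ for all $t$, and $\mathbb EN_X(t)\le Ct^2$ for $t\le1$. Together with (F3) and Markov's inequality at integer $t$, this gives the first two conditions. For the third, it is enough to show that $\mathbb E\mathcal D_X(s)\le Ce^{2s}/g^2$.

Let $U$ be the set of unit vectors whose geodesic stops minimizing before time $s$. In polar coordinates, $|X|^2\mathcal D_X(s)\le e^s|U|$.

Take a vector of $U$ based at $x$. Its cut point is joined to $x$ by a second minimizing geodesic, and the two geodesics form an essential simple closed curve. Hence the lifted ray crosses the bisector of $\tilde x$ and $\beta\tilde x$, where the deck transformation $\beta$ represents a loop $\sigma$ of simple type with $|\sigma|\le2s$. This bisector is seen from $\tilde x$ under an angle of at most $Ce^{-|\sigma|/2}$. Grouping the loops by integer length, Proposition 1 gives
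$$\mathbb E|U|\le C\sum_{t\le2s+1}e^{-t/2}e^t\le C'e^s.\qquad∎$$

## 5 Key lemmas for lower deviation

Identify $G=PSL_2(\mathbb R)$ with the unit tangent bundle of the hyperbolic plane $\mathbb H$, the identity being a vector at a point $o$. Right multiplication by $a_t$ is the geodesic flow, and right multiplication by $\varrho_\theta$ is rotation by the angle $\theta$. Haar measure is area times angle, so $T^1X$ has volume $V=8\pi^2(g-1)$.

A vector $v\in T^1X$ defines coverings $u\mapsto vu$ from $G$ to $T^1X$ and $z\mapsto vz$ from $\mathbb H$ to $X$. Thus $vo$ is the base point of $v$. The deck group is $\Lambda_v=\{\beta:v\beta=v\}$. Its nontrivial elements are the
$$[\theta,t,\theta']:=\varrho_\theta\, a_t\,\varrho_{\pi-\theta'}$$
for which there is a loop of length $t$ that leaves in direction $\theta$ and whose reversal leaves in direction $\theta'$.

In Sections 5 and 6 we fix an integer $m\ge1$ and reals $K\ge100$ and $\lambda_0>0$. We take $\lambda\in[\lambda_0,2\log g]$ and put
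$$\ell=2r(\lambda),\quad k=\lceil(\log g)^K\rceil,\quad D=\tfrac1{100}\log k,\quad \delta=k^{-4},\quad n=k^{30},\quad \epsilon=k^{-9/10},\quad\theta_i=\tfrac{2\pi i}k .$$
A *pattern* is a finite subset of the closed ball $B(o,D)$ that contains $o$. We fix patterns $F_1,\dots,F_m$. The genus is large, and the constants $c,C>0$ may depend on $m,K,\lambda_0$. All estimates are uniform in $\lambda$ and in the patterns.

### 5.1 The function $\Theta$

For $z$ with polar coordinates $(\rho,\phi)$, let $P_z(\theta)=(\cosh\rho-\sinh\rho\cos(\theta-\phi))^{-1}$ be the Poisson kernel. For a pattern $F$, define
$$\Psi_F(\theta,\theta')=\max_{z\in F}P_z(\theta)P_z(\theta'),\qquad\Theta(F)=\frac1{4\pi^2}\iint\Psi_F,\qquad \ell_{ij}=\ell+\log\Psi_F(\theta_i,\theta_j).$$
Note that $1\le\Psi_F\le e^{2D}$, so $\lambda\Psi_F\le2k^{3/100}$.

Call $\beta\in G$ *$F$-short* if $d(z,\beta z)\le\ell$ for some $z\in F$. Then $vF\subset T_\lambda$ exactly when no loop at $vo$ is $F$-short.

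**Lemma 5.** *(i) Suppose $|\theta-\theta_i|\le\pi/k$ and $|\theta'-\theta_j|\le\pi/k$. Then $[\theta,t,\theta']$ is $F$-short if $0\le t\le\ell_{ij}-\epsilon$, and is not $F$-short if $t>\ell_{ij}+\epsilon$. Moreover*
$$\sum_{1\le i<j\le k}\frac{2\lambda}{k^2}\Psi_F(\theta_i,\theta_j)=\lambda\Theta(F)+o(1).$$

*(ii) For every $z\in F$, $\Theta(F)\ge1+c\min(1,d(o,z))$.*

*(iii) Let $Z\subset\mathbb R^2=T_o\mathbb H$ be finite and contain $0$, and let $\mathrm{Per}(Z)$ be the perimeter of its convex hull. As $x\downarrow0$,*
$$\Theta(\exp_o(xZ))=1+\tfrac2{\pi^2}\mathrm{Per}(Z)\,x+O(x^2).$$

*Proof.* (i) Let $\beta=[\theta,t,\theta']$ and $z\in F$. In the hyperboloid model, $\cosh d(z,\beta z)$ is the Lorentz product of $\varrho_{-\theta}z$ and $a_t\varrho_{\pi-\theta'}z$. Expanding it gives
$$2\cosh d(z,\beta z)=\frac{e^t}{P_z(\theta)P_z(\theta')}+O(e^{2D}).$$
Also $|(\log P_z)'|\le\sinh D$. So $\log\Psi_F$ varies by $O(k^{-99/100})$ when its arguments move by $\pi/k$. Both claims follow.

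(ii) We have $\Theta(F)\ge\frac1{2\pi}\int\max(1,P_z)$. Bound the integrand below by $P_z$ on the half-circle facing $z$, and by $1$ on the other half. This gives $\Theta(F)\ge\frac32-\frac1\pi\arcsin(1/\cosh d(o,z))$.

(iii) Let $e_\theta$ be the unit vector of angle $\theta$. For $z=\exp_o(x\zeta)$ we have $P_z(\theta)=1+x\,\zeta\cdot e_\theta+O(x^2)$. For uniform angles, $e_\theta+e_{\theta'}$ is isotropic with mean length $4/\pi$. By Cauchy's formula, the average of $\max_{\zeta\in Z}\zeta\cdot e_\theta$ is $\mathrm{Per}(Z)/2\pi$. ∎

### 5.2 A noisy geodesic flow

Give $G$ the Sasaki metric, which is left invariant, and let $B_\delta$ be the ball of radius $\delta$ around the identity. The *free walk* from $u_0$ is the sequence $(u_j)_{j\in\mathbb Z}$ with
$$u_{j+1}=u_j\,a_1\,\xi_{j+1},$$
where the $\xi_j$ are independent and uniform in $B_\delta$. Let $\mu_j$ be the density of $u_0^{-1}u_j$. The image of the walk in $T^1X$ has the doubly stochastic transition densities
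$$Q^j(vu,vu')=\sum_{\beta\in\Lambda_v}\mu_j(u^{-1}\beta u').$$

We use the shadowing lemma for the geodesic flow [9] in the following form. Every trajectory $(u_j)$ follows a unique oriented geodesic line at bounded distance. The tangent vectors $\hat u_j$ of this line at the points nearest to $u_jo$ satisfy
$$\hat u_j\in u_jB_{C\delta},\qquad \hat u_{j+1}=\hat u_j\,a_{t_j},\qquad|t_j-1|\le C\delta.\tag{2}$$

**Lemma 6.** *(i) Fix $h>0$. If $X\in\mathcal H(h)$ and $j\ge k^{12}$, then $|VQ^j-1|\le1/g$ everywhere.*

*(ii) Let $t\ge3$ be an integer and let $v\in T^1X$ satisfy $\mathrm{inj}(vo)>2t$. Then $Q^j(v,\cdot)$ and $Q^j(\cdot,v)$ are at most $Ck^{24}e^{-t/2}$ for all $j\ge t$.*

*Proof.* (i) Let $R$ be the right action of $G$ on $L^2(T^1X)$. Take a real $f$ with mean $0$ and norm $1$. Put $\chi(u)=\|R_uf-f\|$ and
$$\eta^2:=1-\|Qf\|^2=\tfrac12\,\mathbb E\,\chi(\xi_1^{-1}\xi_2)^2 .$$
The density of $\xi_1^{-1}\xi_2$ is at least $c/|B_\delta|$ on $B_{\delta/2}$. So the average of $\chi$ over $B_{\delta/2}$ is at most $C\eta$. Averaging the inequality $\chi(u)\le\chi(\xi)+\chi(\xi^{-1}u)$ over $\xi\in B_{\delta/4}$ gives $\chi\le C\eta$ on $B_{\delta/4}$. By subadditivity,
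$$\chi(u)\le C\eta\,\delta^{-1}(1+d(o,uo))\qquad(u\in G).$$

Now average $R_uf$ over $u$, with $uo$ distributed according to the heat kernel at time one and the direction of $u$ uniform. The result is the heat operator applied to the fibre average of $f$. By Cheeger's inequality its norm is at most $e^{-h^2/4}$. Thus $1-e^{-h^2/4}\le C\eta/\delta$, and $Q$ has norm at most $e^{-c\delta^2}$ on functions of mean zero.

The systole exceeds $2\delta$, so $Q^1\le1/|B_\delta|$. Cauchy–Schwarz then gives $|Q^j-1/V|\le C\delta^{-3}e^{-c\delta^2j}$, which proves (i).

(ii) Condition on $\xi_2,\dots,\xi_{t-1}$ and put $u=a_1\xi_2\cdots a_1\xi_{t-1}a_1$. By (2), $d(o,uo)\ge t/2$. A circle of this radius meets a unit ball in an angle $O(e^{-t/2})$. So $\xi_1uo$ lies in a given unit ball with probability at most $C\delta^{-3}e^{-t/2}$. Since $\xi_t$ has density at most $C\delta^{-3}$, we get $\mu_t\le C\delta^{-6}e^{-t/2}$.

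The walk moves by at most $2t$ in $t$ steps. So at most one term is nonzero in the sums defining $Q^t(v,\cdot)$ and $Q^t(\cdot,v)$. Double stochasticity extends the bound to $j\ge t$. ∎

### 5.3 The environment

Consider the line whose ends are seen from $o$ in the directions $\pm(\pi/k-\pi/k^2)$. Let $b\in G$ be tangent to it at its point nearest to $o$, and put $b_i=\varrho_{\theta_i}b$. We have $d(o,bo)\le\log k$. Hence conjugation by $b_i$ maps $B_{C\delta}$ into a ball of radius $O(k^{-3})$.

Let $\mathbf v=(v_1,\dots,v_m)$ be vectors in $T^1X$. A *system* is a family $\Gamma=(\gamma_{p,i})_{p\le m,\,i\le k}$ with $\gamma_{p,i}\in\Lambda_{v_p}$ whose weight
$$\mathrm{wt}(\Gamma):=\prod_{p,i}V\mu_n(b_i^{-1}\gamma_{p,i}b_i)$$
is positive. For each $(p,i)$ there is then a trajectory with $u_0=b_i$ and $u_{j+n}=\gamma_{p,i}u_j$. By (2), $\gamma_{p,i}$ is hyperbolic and its axis has a tangent vector in $b_iB_{C\delta}$. The axis projects to a closed geodesic of length at most $2n$, which we call a *curve* of $\Gamma$.

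Let $H_{p,i}$ be the closed half-plane bounded by the axis and not containing $o$. Its ends are within $O(k^{-3})$ of the directions $\theta_i\pm(\pi/k-\pi/k^2)$. So for fixed $p$ these half-planes are disjoint, and the ray from $o$ in direction $\theta$
$$\begin{aligned}&\text{enters }H_{p,i}\text{ before time }3\log k&&\text{if }|\theta-\theta_i|\le\pi/k-2\pi/k^2,\\&\text{never enters }H_{p,i}&&\text{if }|\theta-\theta_i|\ge\pi/k-\pi/(2k^2).\end{aligned}\tag{3}$$

If $X\in\mathcal H(h)$, Lemma 6(i) gives
$$\sum_\Gamma\mathrm{wt}(\Gamma)=\prod_{p,i}VQ^n(v_pb_i,v_pb_i)=1+o(1).\tag{4}$$
Normalizing the weights defines the *random system*. It is generated by $mk$ independent walks $(u^{p,i}_j)_j$. Each starts from $b_i$, is conditioned to close up in $T^1X$ at time $n$, and is extended by $u_{j+n}=\gamma_{p,i}u_j$.

Let $n_1,n_2\ge0$ with $n_1+n_2\le2n/3$. On the window $[-n_1,n_2]$, such a walk has density
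$$\frac{Q^{n-n_1-n_2}(v_pu_{n_2},v_pu_{-n_1})}{Q^n(v_pb_i,v_pb_i)}\le2\tag{5}$$
with respect to the free walk.

Fix a width $w\in[50\log k,\bar w]$. The *collar* of a curve is the quotient by $\langle\gamma_{p,i}\rangle$ of the part of $H_{p,i}$ within distance $w$ of the axis. We call $\Gamma$ *admissible* if the following two conditions hold.

* The collars embed in $X$ with pairwise disjoint images.
* For each $(p,i)$, the perpendicular from $o$ to the axis, with its last point removed, projects outside all the collars.

In that case the curves are simple and disjoint. Remove their preimage under $z\mapsto v_pz$ from $\mathbb H$. The component of $o$ is convex, and the $k$ axes belong to its boundary.

Cutting $X$ along the curves gives a surface $Y$ with geodesic boundary, which is our *environment*. Each curve has an *outer* copy, on the side of its collar, and an *inner* copy. Given $\tau=(\tau_{p,i})$, let $X_\tau$ be obtained by gluing each inner tangent vector $e$ of the curve $(p,i)$ to the outer vector $ea_{\tau_{p,i}}$. Under $\mathbf P_\tau$, the twists are independent and uniform modulo the lengths of the curves.

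The vectors $v_p$ lie in $Y$. Twisting changes neither the component of $o$ nor its stabilizer. So the same elements $\gamma_{p,i}$ of $G$ form an admissible system on $(X_\tau,\mathbf v)$, with the same weight. For $\Phi\ge0$, put
$$\mathbf M(\Phi):=\mathbb E\Big[V^{-m}\int d\mathbf v\sum_{\Gamma\text{ admissible}}\mathrm{wt}(\Gamma)\,\Phi(X,\mathbf v,\Gamma)\Big].$$

**Lemma 7.** *(i) $\mathbf M(\Phi)=\mathbf M\big(\mathbf E_\tau\Phi(X_\tau,\mathbf v,\Gamma)\big)$.*

*(ii) Fix $h>0$ and let $\Gamma$ be admissible. If $X\in\mathcal H(h)$, then $X_\tau\in\mathcal H(h/4)$ for all $\tau$. If $w=\bar w$ and $X\in\mathcal G$, then $X_\tau\in\mathcal G'$ for all $\tau$.*

*Proof.* (i) Group the systems according to their ordered, oriented multicurve. Summing over multicurves and integrating over $\mathcal M_g$ amounts to integrating over the cover of $\mathcal M_g$ on which a multicurve is marked. By (F1), twisting each curve by a fixed fraction of its length preserves the volume of this cover. The remaining integral over $\mathbf v$, the sum over systems with the given multicurve, and the weights depend only on $Y$. Averaging over the fractions gives (i).

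(ii) A geodesic that leaves a curve into its collar moves away from the curve until it exits the collar. Hence:

(∗) Along a closed geodesic, or a geodesic arc with ends outside the collars, each crossing of a curve comes with its own passage through a collar, of length at least $w$.

In particular $X$ and $X_\tau$ have the same closed geodesics of length less than $w$. This takes care of the systole and of $N_X$.

Let $A\subset X_\tau$ have at most half the total area, with boundary transverse to the curves. Let $L$ be the length of its intersection with the curves. From each point of this intersection, follow the perpendicular across the collar. It either stays in $A$ or meets $\partial A$. Since projection onto the curve is $1$-Lipschitz,
$$L\le |A|/\sinh w+|\partial A|.$$
Seen in $X$, the set $A$ has boundary length at most $|\partial A|+2L$. Thus $h|A|\le3|\partial A|+2|A|/\sinh w$, which gives $h(X_\tau)\ge h/4$.

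Finally, two points joined in $X$ by a segment of length at most $s$ that avoids the curves are still within distance $s$ in $X_\tau$. The vectors whose segment of length $s$ meets a curve have volume at most $Cskn$. So for $1\le s\le\log g$,
$$\mathcal D_{X_\tau}(s)\le\mathcal D_X(s)+Cskn\,e^s/g^2\le\mathcal D_X(s)+g^{-1/2}.\qquad∎$$

Call $\mathbf v$ *spread* if the points $v_po$ have injectivity radius at least $2000w$ and mutual distances at least $2000w$.

**Lemma 8.** *Let $X\in\mathcal G'$ satisfy $N_X(60w)\le e^{120w}$, and let $\mathbf v$ be spread. Then the random system is admissible with probability $1-o(1)$, uniformly in $X$ and $\mathbf v$.*

*Proof.* Call a pair of integers $(j,j')$ *reduced* if $\{0,j,j'\}$ has diameter at most $2n/3$. Every pair of residues modulo $n$ has a reduced representative. Consider two positions $z=u^{p,i}_jo$ and $z'=u^{p',i'}_{j'}o$ with $(j,j')$ reduced. We say that they *collide* in either of the following cases:

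* $p\ne p'$ and $d_X(v_pz,v_{p'}z')\le3w$;
* $p=p'$ and $d(z,\beta z')\le3w$ for some $\beta\in\Lambda_{v_p}\setminus\{1\}$.

Without collisions the system is admissible. Indeed, suppose two distinct points of the collars have the same image in $X$. Lift them to within $w+2$ of two positions with reduced indices. If $p=p'$, the lifts are distinct, because the half-planes are disjoint and distinct points of one collar have distinct lifts. They then differ by some $\beta\ne1$. So the two positions collide in all cases. The same argument, with $j=0$, applies to a point of a perpendicular, which lies within $w$ of $b_io$ and outside the half-planes.

By (5), we may estimate the probability of a given collision for free walks. Call an index $j$ *early* if $|j|<\lceil400w\rceil$, and *late* otherwise. Early positions lie within $900w$ of $o$. Since $\mathbf v$ is spread, they do not collide with each other, and their images have injectivity radius greater than $30w$. By Lemma 6(ii), a late position has density at most $Ck^{24}e^{-200w}$ in $X$.

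Suppose first that the two positions are independent, that is, they belong to different walks or have indices of opposite signs. A collision requires one of them to be late, so it has probability at most $Ck^{24}e^{-197w}$.

Otherwise, by symmetry, they belong to the same walk and $0\le j\le j'$. By (1), the set $\{\mathrm{inj}\le30w\}$ has area at most $2e^{150w}$. So position $j$ lies in it with probability at most $Ck^{24}e^{-50w}$. If it lies outside, no collision is possible when $j'-j<\lceil10w\rceil$. For larger $j'-j$, the Markov property and Lemma 6(ii) bound the probability of a collision by $Ck^{24}e^{-5w}e^{3w}$.

There are $O(k^2n^2)$ pairs, so the total probability is at most $Ck^{86}e^{-2w}\le Ck^{-14}$. ∎

### 5.4 The cost of avoiding short loops

Let $\Gamma$ be admissible. A loop at $v_po$ in $X_\tau$ is *regular of type $(i,j)$*, with $i\ne j$, if:

* it meets the curves exactly twice;
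* its lift from $o$ leaves the component of $o$ through the axis of $\gamma_{p,i}$;
* the lift of its reversal leaves that component through the axis of $\gamma_{p,j}$.

Let $W^p_{ij}=W^p_{ji}$ be the event that there is an $F_p$-short regular loop of this type. Given $Y$, it depends only on $\tau_{p,i}$ and $\tau_{p,j}$. We call $\Gamma$ *balanced* if, for all $p$ and all distinct $i,j,j'$,
$$\Big|\mathbf P_\tau(W^p_{ij})-\frac{2\lambda}{k^2}\Psi_{F_p}(\theta_i,\theta_j)\Big|\le k^{-5/2},\qquad\mathbf P_\tau(W^p_{ij}\cap W^p_{ij'})\le k^{-7/2}.\tag{6}$$
This property is invariant under twisting.

**Lemma 9.** *Uniformly in $X\in\mathcal G'$ and in $\mathbf v$, the probability that the random system is admissible but not balanced is $o(1)$.*

*Proof.* We fix $p$ and drop it from the notation. Write
$$A(\alpha,t_1,t_2)=\{[\theta,t,\theta']:\ |\theta|,|\theta'|\le\alpha,\ t_1\le t\le t_2\}.$$
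This set has volume $4\alpha^2(\cosh t_2-\cosh t_1)$. Put
$$A^+_{ij}=A\big(\tfrac\pi k,\,0,\,\ell_{ij}+2\epsilon\big),\qquad A^-_{ij}=A\big(\tfrac\pi k-\tfrac{3\pi}{k^2},\,\tfrac\ell2,\,\ell_{ij}-2\epsilon\big).$$
Since $e^\ell=8g\lambda$,
$$\frac{|A^\pm_{ij}|}V=\frac{2\lambda}{k^2}\Psi_F(\theta_i,\theta_j)\,(1+O(\epsilon)).\tag{7}$$

*Step 1: loops of $X_\tau$ as arcs of $X$.* Suppose $\Gamma$ is admissible. Let $e_i=\hat u^i_0$ and
$$y_i=v\,e_i\,a_{\tau_i}\,e_i^{-1}\varrho_{\theta_i}\in T^1X.$$
Consider a ray of $X_\tau$ that starts in direction $\theta$ and crosses the $i$-th axis. From that crossing until it next meets a curve, it coincides with the geodesic $t\mapsto y_i\varrho_{\theta-\theta_i}a_to$ of $X$. Therefore a regular loop $[\theta,t,\theta']$ of type $(i,j)$ gives
$$y_j=y_i\,[\theta-\theta_i,\ t,\ \theta'-\theta_j].\tag{8}$$

Conversely, suppose (8) holds, with $\theta$ and $\theta'$ as in the first line of (3) and $6\log k<t\le\ell+2D$. This defines an arc of $X$ from $y_io$ to $y_jo$. It yields a regular loop unless its part between the two crossings meets a curve. By (∗), such a meeting point is within $t-w$ of both ends of the arc. It lies either on a curve other than the $i$-th or on a curve other than the $j$-th. Accordingly, let $\mathcal B_i$ be the set of vectors based within $\ell+2D-w+1$ of a curve of $\Gamma$ other than the $i$-th. It satisfies
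$$|\mathcal B_i|/V\le Ckn\,e^{\ell+2D-w}/g\le k^{-4}.$$

Using (2), write $e_ia_{\tau_i}=\hat u^i_Ja_{xt_J}$ with $0\le J<n$ and $x\in[0,1)$. Under $\mathbf P_\tau$, the pair $(J,x)$ has density $1+O(\delta)$ with respect to the uniform law. Put $\bar y_i=v\,u^i_J\,a_x\,b^{-1}$. Then $y_i\in\bar y_iB_{Ck^{-3}}$.

For $t\ge1$, multiplying $[\theta,t,\theta']$ on both sides by elements of $B_{Ck^{-3}}$ changes its parameters by $O(k^{-3})$. By (3) and Lemma 5(i), we conclude that
$$\{\bar y_j\in\bar y_iA^-_{ij},\ \bar y_i\notin\mathcal B_i,\ \bar y_j\notin\mathcal B_j\}\ \subset\ W_{ij}\ \subset\ \{\bar y_j\in\bar y_iA^+_{ij}\}.\tag{9}$$

*Step 2: the vectors $\bar y_i$ are nearly uniform.* Admissibility is not assumed in this step. Take $q\le3$ distinct walks and a measurable set $\mathcal W\subset(T^1X)^q$. Let $\hat P(\mathcal W)$ be the probability, given the walks, that the corresponding vectors $\bar y$ fall in $\mathcal W$ when the pairs $(J,x)$ are independent and uniform.

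Sample two indices $J,J'$ on each walk. Except with probability $O(k^{12}/n)$, the indices $0,J,J'$ are at least $k^{12}$ apart modulo $n$. By Lemma 6(i), the $2q$ resulting vectors are therefore within total variation $O(k^{-18})$ of independent uniform vectors. Hence
$$\mathbb E\big(\hat P(\mathcal W)-|\mathcal W|/V^q\big)^2=O(k^{-18}).$$
So $\hat P(\mathcal W)$ is within $k^{-4}$ of $|\mathcal W|/V^q$, except with probability $O(k^{-10})$.

We apply this to the $O(k^3)$ events $\{\bar y_j\in\bar y_iA^\pm_{ij}\}$ and $\{\bar y_j\in\bar y_iA^+_{ij},\ \bar y_{j'}\in\bar y_iA^+_{ij'}\}$. We also apply it to $\{\bar y_i\in\mathcal B_i\}$, conditionally on the other walks. With probability $1-o(1)$, all these approximations hold.

*Step 3: uniform vectors.* For independent uniform $y,y',y''$, the event $y'\in yA^+_{ij}$ has probability at most $|A^+_{ij}|/V$. Its intersection with $y''\in yA^+_{ij'}$ has probability at most $|A^+_{ij}||A^+_{ij'}|/V^2$.

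For the lower bound, let $o'=a_{\log k}\,o$ and $s=\lceil\ell_{ij}-2\log k+4\rceil\le\log g$. Let $u\in A^-_{ij}$. The points $o'$ and $uo'$ are within $\pi/2$ of the two points of the segment $[o,uo]$ at distance $\log k$ from its ends. Hence $d(o',uo')\le s$.

The map $u\mapsto yu$ is injective on those $u$ for which $uo'$ lies in the open Dirichlet domain of $\Lambda_y$ centred at $o'$. The other $u\in A_{ij}^-$ have volume at most $2\pi\big(2\pi(\cosh s-1)-|B_X(yo',s)|\big)$. Averaging over $y$, the event $y'\in yA^-_{ij}$ has probability at least $|A^-_{ij}|/V-\mathcal D_X(s)$. Since $X\in\mathcal G'$, we have $\mathcal D_X(s)\le k^{-3}$.

Combining these bounds with (7), (9) and $\lambda\Psi_F\le2k^{3/100}$ gives (6). ∎

We can now use the independence of the groups given the environment.

**Lemma 10.** *Let $\Gamma$ be admissible and balanced, and let $\Omega$ be the event that no $W^p_{ij}$ occurs. Then*
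$$\mathbf P_\tau(\Omega)=(1+o(1))\exp\Big(-\lambda\sum_p\Theta(F_p)\Big).$$
*Moreover $\mathbf P_\tau(E\mid\Omega)\le2\mathbf P_\tau(E)$ for every event $E$ that depends on at most $\sqrt k$ twists.*

*Proof.* Index the events by the pairs $e$ of twists on which they depend. By (6), the probabilities of those involving a given twist sum to at most $\nu:=k^{-9/10}$. For a family $\mathcal J$ of pairs, let $\Omega_{\mathcal J}=\bigcap_{e\in\mathcal J}W_e^c$. We show by induction on $\#\mathcal J$ that $\mathbf P_\tau(\Omega_{\mathcal J})>0$ and that
$$\mathbf P_\tau(E\mid\Omega_{\mathcal J})\le\frac{\mathbf P_\tau(E)}{1-2\nu\,\#S}\le2\mathbf P_\tau(E)\tag{10}$$
whenever $E$ depends on a set $S$ of at most $\sqrt k$ twists.

Positivity follows from (10) applied to $W_e$ and $\mathcal J\setminus\{e\}$. Let $\mathcal J'$ consist of the pairs in $\mathcal J$ that are disjoint from $S$. Then $E$ is independent of $\Omega_{\mathcal J'}$, which settles the case $\mathcal J'=\mathcal J$. Otherwise
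$$\mathbf P_\tau(E\mid\Omega_{\mathcal J})\le\frac{\mathbf P_\tau(E)}{1-\sum_{f\in\mathcal J\setminus\mathcal J'}\mathbf P_\tau(W_f\mid\Omega_{\mathcal J'})},$$
and the sum is at most $2\nu\,\#S$ by induction. This proves (10).

Now take $S=e\notin\mathcal J$. By (10) and (6),
$$\mathbf P_\tau(W_e\mid\Omega_{\mathcal J})\ge\mathbf P_\tau(W_e)-\sum_{f\in\mathcal J\setminus\mathcal J'}\mathbf P_\tau(W_e\cap W_f\mid\Omega_{\mathcal J'})\ge\mathbf P_\tau(W_e)-4k^{-5/2}.$$
Excluding the events one at a time therefore gives
$$\log\mathbf P_\tau(\Omega)=-\sum_e\mathbf P_\tau(W_e)+O(k\nu^2+k^{-1/2}).$$
We conclude by (6) and Lemma 5(i). ∎

## 6 The lower deviation estimate

Given $X$, let $v_1,\dots,v_m$ be independent and uniform in $T^1X$. Let $\mathcal T(d)$ be the event that $X\in\mathcal G'$, the points $v_po$ have mutual distances at least $d$, and $v_pF_p\subset T_\lambda$ for every $p$. Write $\Theta_*=\sum_p\Theta(F_p)$.

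**Proposition 11.** *(a) $\mathbb P\big(\mathcal T(10^5\log k)\big)\le(1+o(1))\,e^{-\lambda\Theta_*}$.*

*(b) If all the patterns lie in $B(o,1)$, then $\mathbb P\big(\mathcal T(5)\big)\ge(1-o(1))\,e^{-\lambda\Theta_*}$.*

### 6.1 Proof of the upper bound

Take $w=50\log k$. Let $\Phi$ be the indicator that $\mathcal T(2000w)$ holds and $\Gamma$ is balanced. On $\mathcal T(2000w)$ we have $\mathrm{inj}(v_po)>r(\lambda)\ge2000w$, so $\mathbf v$ is spread. Lemmas 8 and 9 hold for every such $(X,\mathbf v)$, so their errors act as a factor, however rare the event is. With (4), they give
$$\mathbf M(\Phi)\ge(1-o(1))\,\mathbb P\big(\mathcal T(2000w)\big).$$

Suppose that $\Phi(X_\tau,\mathbf v,\Gamma)=1$. Then $\Gamma$ is balanced and $\tau\in\Omega$. Also $X\in\mathcal H(h_0/16)$, by Lemma 7(ii) applied to $X_\tau$. Using Lemma 7(i), Lemma 10 and (4) in turn,
$$\mathbf M(\Phi)\le(1+o(1))\,e^{-\lambda\Theta_*}\,\mathbf M\big(X\in\mathcal H(h_0/16)\big)\le(1+o(1))\,e^{-\lambda\Theta_*}.\qquad∎$$

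### 6.2 Proof of the lower bound

Take $w=\bar w$. We must now exclude the loops that are not regular. Call a loop $\sigma$ at $v_po$ *stray* if it is not regular, is of simple type, has length at most $\ell+2$, and satisfies
$$d_Y(v_po,\sigma(t))\ge\min(t,|\sigma|-t)-3\tag{11}$$
whenever $\sigma(t)$ lies on a curve. Here $d_Y$ is the path metric of $Y$, and $\sigma(t)$ is taken on the inner copy. Let $\mathcal E(X,\mathbf v,\Gamma)$ be the total number of stray loops at the $m$ points.

**Lemma 12.** $\mathbf M\big(\mathcal E\,\mathbf 1\{X\in\mathcal G',\ \min_p\mathrm{inj}(v_po)\ge w/2\}\big)\le C\lambda/k$.

*Proof.* Fix $X\in\mathcal G'$, an index $p$ and a point $x=v_po$ with $\mathrm{inj}(x)\ge w/2$. Fix a loop $\sigma$ at $x$ with length at most $\ell+2$ and angle greater than $2\pi/k$. The direction of $v_p$, the other vectors and the system remain random. By Proposition 1 and (4), it suffices to show that $\Gamma$ is admissible and $\sigma$ is stray with probability $O(1/k)$.

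Put $t=\lceil w/100\rceil$ and consider only indices $|j|\le n/2$. The following three properties hold with probability $1-O(1/k)$.

1. Each of the two directions of $\sigma$ is within $\pi/k-2\pi/k^2$ of some $\theta_i$. This is because the direction of $v_p$ is uniform.
2. No position of a walk attached to $v_{p'}$, $p'\ne p$, is within distance $2$ of $\sigma$. Indeed $v_{p'}$ is uniform, so by (5) each such position has density at most $2/|X|$.
3. No position with $|j|\ge t$ of a walk attached to $v_p$ is within distance $2$ of $\sigma$. By (5) and Lemma 6(ii), this fails with probability at most $C\ell kn\,k^{24}e^{-t/2}$, and $t/\log k\to\infty$.

Assume these properties, admissibility and (11). By the first property and (3), $\sigma$ and its reversal leave through two different axes, both before time $3\log k$.

Consider any point at which $\sigma$ meets a curve. By the other two properties, it has a lift $z$ on the axis of some $\gamma_{p,i}$ with $d(o,z)\le w/40$. By convexity, $[o,z]$ projects to a path in $Y$. So by (11), the meeting occurs within time $w/40+3$ of one end of $\sigma$. Since $\mathrm{inj}(x)\ge w/2$, that end of $\sigma$ lifts to $[o,z]$. A ray from $o$ meets at most one of the $k$ axes, and only once. The meeting is therefore one of the two crossings already found, and $\sigma$ is regular. ∎

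*Stray loops are the only obstruction.* Suppose $\tau\in\Omega$ but $\mathrm{inj}(v_pz)\le r(\lambda)$ in $X_\tau$ for some $z\in F_p$. Let $\beta$ represent a shortest loop at $v_pz$. This loop is simple and both of its halves are minimizing. Let $\sigma$ be the loop at $v_po$ represented by the same $\beta$. It is $F_p$-short, of simple type, and of length at most $\ell+2$.

When parametrized proportionally, the two loops stay within distance $1$ of each other. This gives (11) for the metric of $X_\tau$, and hence for the larger metric $d_Y$. Since $\tau\in\Omega$, the loop $\sigma$ is not regular. So it is stray.

*Conditioning on $\Omega$.* For a set $S$ of curves, let $E_S$ be the event that some stray loop meets exactly the curves in $S$. Such a loop lies in the surface obtained from $Y$ by gluing only those curves. That surface has geodesic boundary, so it also contains the closed geodesic homotopic to the loop. Hence $E_S$ depends only on the twists in $S$. By (∗), it is empty unless $\#S\le\ell+2\le\sqrt k$. Lemma 10 gives
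$$\mathbf P_\tau(\mathcal E>0\mid\Omega)\le2\sum_S\mathbf P_\tau(E_S)\le2\,\mathbf E_\tau\mathcal E.\tag{12}$$

*End of the proof.* Let $\mathcal K$ be the set of triples with $X\in\mathcal G$, $\mathbf v$ spread, and $\Gamma$ admissible and balanced. Since $e^{\bar w}=g^{o(1)}$, Proposition 1 and the area of balls show that $\mathbf v$ is spread with probability $1-o(1)$. By Lemmas 4, 8 and 9 and by (4), $\mathbf M(\mathcal K)=1-o(1)$.

On $\mathcal K$, every $X_\tau$ belongs to $\mathcal G'$. By (∗), the points $v_po$ have injectivity radius at least $w/2$ and mutual distances at least $w$ in $X_\tau$. Lemmas 7(i) and 12 therefore give $\mathbf M(\mathbf 1_{\mathcal K}\mathbf E_\tau\mathcal E)\le C\lambda/k$. Using (4), Lemma 7(i), Lemma 10 and (12),
$$(1+o(1))\,\mathbb P(\mathcal T(5))\ \ge\ \mathbf M(\mathcal T(5))\ \ge\ \mathbf M\big(\mathbf 1_{\mathcal K}\,\mathbf P_\tau(\Omega)\,(1-2\mathbf E_\tau\mathcal E)\big)\ \ge\ (1-o(1))\,e^{-\lambda\Theta_*}.\qquad∎$$

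## 7 Proof of Theorems 2 and 3

We use Proposition 11 with the exponents $K_j=10^{8j}$, $j\ge1$. Let $k_j$ and $D_j$ be the corresponding values of $k$ and $D$. Then $D_{j+1}\ge10^5\log k_j$, and $D_j=O(\log\log g)$ for each fixed $j$. The class $\mathcal G'$ does not depend on $j$. Put $I_1=1$ and
$$I_q(\rho)=\int_{B(o,\rho)^{q-1}}e^{-\lambda\left(\Theta(\{o,z_2,\dots,z_q\})-1\right)}\,dz_2\cdots dz_q .$$

### 7.1 Proof of Theorem 3

The hypothesis implies $\lambda\le\log g+3\log\log g$. Let $Z=e^\lambda\,\mathbf 1_{\mathcal G'}\,|T_\lambda|/|X|$. Proposition 11(b) gives $\mathbb EZ\ge1-o(1)$.

In $\mathbb EZ^2$, pairs of points at distance greater than $D_2$ contribute at most $1+o(1)$. This is Proposition 11(a) with $K_1$ and $m=2$. For the other pairs we use the same statement with $K_2$ and $m=1$. By Lemma 5(ii), they contribute at most
$$\frac{2e^\lambda I_2(D_2)}{|X|}\le\frac{Ce^\lambda}g\big(\lambda^{-2}+e^{D_2-c\lambda}\big)=o(1).$$
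Hence $\mathbb E(Z-1)^2\to0$, and we conclude by Lemma 4. ∎

### 7.2 Moments in the critical window

Fix $y\in\mathbb R$ and put
$$\lambda=\lambda_y:=\log g+2\log\log g+y,\qquad\mathcal A_y:=\lambda^2\,|T_\lambda|\,\mathbf 1_{\mathcal G'}.$$
Note that $\lambda^2|X|e^{-\lambda}\to a:=4\pi e^{-y}$. Let $\kappa=2/\pi^2$. For $1\le\rho=O(\log\log g)$ we have
$$\lambda^{2(q-1)}I_q(\rho)\ \longrightarrow\ c_q:=\int_{(\mathbb R^2)^{q-1}}e^{-\kappa\,\mathrm{Per}(\{0,\zeta_2,\dots,\zeta_q\})}\,d\zeta,\qquad c_1=1.\tag{13}$$
Indeed, by Lemma 5(ii), the configurations with a point outside $B(o,1)$ contribute at most $(\log g)^{O(1)}e^{-c\lambda}$. For the others, substitute $z_i=\exp_o(\zeta_i/\lambda)$. Lemma 5(iii) gives the limit of the integrand, and Lemma 5(ii) dominates it by $Ce^{-c\max|\zeta_i|}$.

We claim that, for each fixed $q$,
$$\mathbb E\mathcal A_y^q\ \longrightarrow\ \sum_{\mathcal P}\ \prod_{S\in\mathcal P}a\,c_{\#S},\tag{14}$$
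where $\mathcal P$ ranges over the partitions of $\{1,\dots,q\}$. Write $|T_\lambda|^q$ as an integral over $q$-tuples of points. Given a partition, represent the first point of the $p$-th block as $v_po$, with $v_p$ in a uniform direction. Represent the other points of that block as $v_pz$. When $v_po\in T_\lambda$, the map $z\mapsto v_pz$ is injective and preserves area on all the balls used below.

For the lower bound, keep the tuples in which the first points of the blocks are at least $5$ apart, and each block lies within distance $1$ of its first point. Different partitions give disjoint sets of tuples. Fubini's theorem, Proposition 11(b) and (13) give the lower bound in (14).

For the upper bound, assign to each tuple the least $j\le q^2$ such that no mutual distance lies in $(D_j,D_{j+1}]$. Being within distance $D_j$ is then an equivalence relation on the tuple. It defines a partition $\mathcal P$ whose blocks are more than $D_{j+1}$ apart. By Proposition 11(a) with $K_j$, the tuples with given $(j,\mathcal P)$ contribute at most
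$$(1+o(1))\prod_{S\in\mathcal P}\lambda^{2\#S}\,|X|\,e^{-\lambda}\,I_{\#S}(D_j).$$
If $j>1$, some block has two points more than $D_{j-1}$ apart. One of the integrals may then be restricted to configurations with a point outside $B(o,1)$, so the contribution tends to $0$. The terms with $j=1$ give (14).

### 7.3 End of the proof of Theorem 2

Consider the isotropic Poisson line process in the plane for which a convex set is hit, on average, by $\kappa$ times its perimeter many lines. Let $\mathcal C$ be the cell containing the origin. Points lie in $\mathcal C$ exactly when no line hits their convex hull with $0$. Hence $c_q=\mathbb E|\mathcal C|^{q-1}$.

The quantity $\mathbb E(1/|\mathcal C|)$ is the mean number of cells per unit area. This equals the mean number of vertices per unit area, which is $\pi\kappa^2=4/\pi^3$ (see [16]).

Let $\Sigma_y$ be a compound Poisson variable with Lévy measure $a\,x^{-1}\,\mathbb P(|\mathcal C|\in dx)$. Its cumulants are $ac_q$, so its moments are the limits in (14). Moreover
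$$\mathbb P(\Sigma_y=0)=\exp\big(-4a/\pi^3\big)=\exp\big(-16e^{-y}/\pi^2\big).$$

Since $\mathrm{Per}\ge2\max|\zeta_i|$, we have $c_{q+1}\le C^q(2q)!$. Thus $\sqrt{|\mathcal C|}$ has a finite exponential moment, and so does $\sqrt{\Sigma_y}$, by subadditivity of the square root. By Carleman's criterion on the half-line, the law of $\Sigma_y$ is determined by its moments among laws on $[0,\infty)$. Therefore $\mathcal A_y$ converges in law to $\Sigma_y$.

If $\mathrm{Emb}(X)\le r(\lambda_y)$, then $\mathcal A_y=0$. Hence
$$\limsup_{g\to\infty}\mathbb P\big(\mathrm{Emb}(X)\le r(\lambda_y)\big)\le\mathbb P(\Sigma_y=0).$$

Conversely, let $y'<y$, and suppose that $X\in\mathcal G'$ and $\mathrm{Emb}(X)>r(\lambda_y)$. The injectivity radius is $1$-Lipschitz, so $T_{\lambda_{y'}}$ contains an embedded disc of radius
$$r(\lambda_y)-r(\lambda_{y'})\sim\frac{y-y'}{2\log g}.$$
Thus $\mathcal A_{y'}\ge(y-y')^2/2$ for large $g$. By Lemma 4,
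$$\liminf_{g\to\infty}\mathbb P\big(\mathrm{Emb}(X)\le r(\lambda_y)\big)\ \ge\ \liminf_{g\to\infty}\mathbb P\big(\mathcal A_{y'}<(y-y')^2/2\big)\ \ge\ \mathbb P(\Sigma_{y'}=0).$$
Letting $y'\uparrow y$ proves the theorem. ∎

## References

[1] N. Anantharaman, L. Monk (2025). Friedman–Ramanujan functions in random hyperbolic geometry and application to spectral gaps II. Preprint.

[2] V. Bansaye, J. Berestycki (2009). Large deviations for branching processes in random environment. *Markov Process. Related Fields* 15.

[3] R. Bauerschmidt, J. Huang, H.-T. Yau (2019). Local Kesten–McKay law for random regular graphs. *Comm. Math. Phys.* 369.

[4] C. Bavard (1996). Disques extrémaux et surfaces modulaires. *Ann. Fac. Sci. Toulouse Math.* 5.

[5] R. Boppana, J. Spencer (1989). A useful elementary correlation inequality. *J. Combin. Theory Ser. A* 50.

[6] P. Buser (1992). *Geometry and Spectra of Compact Riemann Surfaces*. Birkhäuser.

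[7] B. Dozier, J. Sapir (2023). Counting geodesics on expander surfaces. Preprint.

[8] P. Erdős, L. Lovász (1975). Problems and results on 3-chromatic hypergraphs and some related questions. In *Infinite and Finite Sets*. North-Holland.

[9] T. Fisher, B. Hasselblatt (2019). *Hyperbolic Flows*. European Mathematical Society.

[10] P. Hall (1988). *Introduction to the Theory of Coverage Processes*. Wiley.

[11] Y. He, Y. Shen, Y. Wu, Y. Xue (2023). Non-simple systoles on random hyperbolic surfaces for large genus. arXiv:2308.16447.

[12] W. Hide, D. Macera, J. Thomas (2025). Spectral gap with polynomial rate for Weil–Petersson random surfaces. arXiv:2508.14874.

[13] G. Huang (2026). The shortest figure-eight geodesics on random hyperbolic surfaces. arXiv:2611.28633.

[14] S. Janson (1986). Random coverings in several dimensions. *Acta Math.* 156.

[15] J. Kahn, V. Marković (2012). Immersing almost geodesic surfaces in a closed hyperbolic three manifold. *Ann. of Math.* 175.

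[16] R. E. Miles (1964). Random polygons determined by random lines in a plane. *Proc. Nat. Acad. Sci. USA* 52.

[17] M. Mirzakhani (2007). Simple geodesics and Weil–Petersson volumes of moduli spaces of bordered Riemann surfaces. *Invent. Math.* 167.

[18] M. Mirzakhani (2013). Growth of Weil–Petersson volumes and random hyperbolic surfaces of large genus. *J. Differential Geom.* 94.

[19] M. Mirzakhani, B. Petri (2019). Lengths of closed geodesics on random surfaces of large genus. *Comment. Math. Helv.* 94.

[20] L. Monk (2022). Benjamini–Schramm convergence and spectra of random hyperbolic surfaces of high genus. *Anal. PDE* 15.

[21] L. Monk, J. Thomas (2022). The tangle-free hypothesis on random hyperbolic surfaces. *Int. Math. Res. Not.*; arXiv:2008.09363.

[22] S. Wolpert (1985). On the Weil–Petersson geometry of the moduli space of curves. *Amer. J. Math.* 107.

[23] N. Wormald (1999). Models of random regular graphs. In *Surveys in Combinatorics*. Cambridge University Press.
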